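\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Rot}{\mathcal R}

\begin{document}

\title{Emergence of uniformly hyperbolic attractors from the triple Hopf instability for a set of parameters of positive density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider real-analytic three-parameter unfoldings of an equilibrium state with three non-resonant pairs of purely imaginary eigenvalues. No symmetry is assumed. We prove that for an open set of cubic coefficients, almost all frequencies, and almost all higher-order terms, this bifurcation creates uniformly hyperbolic strange attractors. They exist for a set of parameter values $\mu$ which has positive logarithmic density at the bifurcation point. Inside an open cone, this density can be arbitrarily close to one. The attractors are solenoids over endomorphisms of the two-dimensional torus. They are produced by exponentially small effects which no truncated normal form detects, yet their top Lyapunov exponent is of order $|\mu|^{3/2}\sqrt{\ln(1/|\mu|)}$. Thus, the transition to structurally stable chaos proposed by Ruelle and Takens has positive probability in typical finite-parameter families.
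\end{abstract}

\section{Introduction and main results}\label{sec1}

Ruelle and Takens suggested \cite{RT} that the instability of several oscillatory modes may produce a structurally stable strange attractor instead of a quasiperiodic motion. The theorems of \cite{RT,NRT} construct such attractors by specially designed perturbations of a linear flow on a torus. They do not tell whether these attractors are met in a typical family with finitely many parameters, or how often. KAM theory and numerical experiments \cite{GOY} indicate that chaos on a weakly perturbed torus is rare.

Much is known about chaos near degenerate equilibria. Shilnikov loops appear in unfoldings of a triple zero eigenvalue \cite{ACST,IR} and, inside extremely narrow wedges, in unfoldings of the Hopf-zero singularity \cite{BV,BIS}. The strange attractors obtained in this way are not robust. Robust ones were found under symmetry assumptions: Lorenz attractors in the $\mathbb Z_2$-symmetric case \cite{SST,CTZ}, and Lorenz attractors and Sim\'o angels in the $\mathbb Z_4$-symmetric case studied by Karatetskaia, Kazakov, Safonov, and Turaev \cite{KKST}. These attractors are pseudohyperbolic but not hyperbolic, and the regions where their existence is proved have zero density at the bifurcation point. Uniformly hyperbolic attractors are known to arise at certain global bifurcations \cite{ST}.

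In this paper we show that a local bifurcation of codimension three, without symmetry or resonances, creates uniformly hyperbolic attractors, and that it can do so for most parameter values in an open cone. To our knowledge, neither statement was known for typical analytic unfoldings of a multiple Hopf bifurcation.

Consider a real-analytic family of vector fields in $\mathbb R^6=\mathbb C^3$ which depends on $\mu\in\mathbb R^3$. Let the origin be an equilibrium state whose eigenvalues at $\mu=0$ are $\pm i\omega_1,\pm i\omega_2,\pm i\omega_3$, with $\omega_j>0$ rationally independent. In a generic family, the doubled real parts of the eigenvalues can be taken as the parameters $\mu_j$. For any $M\geq3$, a polynomial change of coordinates brings the family to the form
\begin{equation}\label{NF}
\dot z_j=\Bigl(i\omega_j+\tfrac12F_j(|z_1|^2,|z_2|^2,|z_3|^2,\mu)\Bigr)z_j+R_j(z,z^*,\mu),\qquad j=1,2,3.
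\end{equation}
Here the star denotes complex conjugation, $R_j=O(|z|^{M+1})$ is analytic, and $F_j(I,\mu)$ is a polynomial in $I$ such that
$$
F_j(I,\mu)=\mu_j+i\beta_j(\mu)-\sum_lB_{jl}I_l+O(|I|^2+|\mu||I|),
$$
with real $\beta_j$, $\beta_j(0)=0$, and complex $B_{jl}$. The index $j$ is always taken modulo $3$.

We now say what ``almost all higher-order terms'' means. Put $z^{[n]}=z^n$ for $n\geq0$ and $z^{[n]}=(z^*)^{|n|}$ for $n<0$. For $k\in\mathbb Z^2$, let $|k|=|k_1|+|k_2|$. Starting with an \emph{arbitrary} analytic remainder $R$, replace
\begin{equation}\label{random}
R_{j+2}\quad\text{by}\quad R_{j+2}+\sum_{|k|>M}c_{j,k}\,z_j^{[k_1]}z_{j+1}^{[k_2]},\qquad j=1,2,3.
\end{equation}
The coefficients $c_{j,k}\in\mathbb C$ are independent and uniformly distributed in the discs $|c_{j,k}|\leq r_0^{|k|}$, where $r_0\in(0,1]$ is arbitrary. This perturbation is analytic, is independent of $\mu$, and is as small as we wish. A property which holds almost surely for every $R$ is prevalent in the sense of \cite{HSY}.

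The \emph{lower logarithmic density} of a set $\mathcal H$ in an open cone $\mathcal C\subset\mathbb R^n$ is
$$
\liminf_{\eps\to0}\ \int_{\mathcal H\cap\{\eps<|\mu|<1\}}\frac{d\mu}{|\mu|^n}\ \Big/\int_{\mathcal C\cap\{\eps<|\mu|<1\}}\frac{d\mu}{|\mu|^n}.
$$
We use it for $n=3$ and for the half-line. It gives equal weight to all scales of $|\mu|$. By a \emph{solenoid} we mean a transitive uniformly hyperbolic attractor whose Poincar\'e map is conjugate to the natural extension of a non-invertible hyperbolic endomorphism of $\mathbb T^2$, see Section \ref{sec2}.

\begin{theorem}\label{th1}
There is a set $\mathcal W\subset\mathbb R^3_+$ of full measure with the following property. For every $\alpha<1$ there exist a non-empty open set $\mathcal U$ of pairs $(\omega,B)$ and a non-empty open cone $\mathcal C\subset\mathbb R^3$ such that, if $(\omega,B)\in\mathcal U$, $\omega\in\mathcal W$, and the family is normalized up to a sufficiently high order $M$, then, almost surely, the set of $\mu$ for which system \eqref{NF}, \eqref{random} has a solenoid in the ball $|z|<|\mu|^{1/3}$ has lower logarithmic density at least $\alpha$ in $\mathcal C$.
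\end{theorem}

This follows from a more precise statement about the rays $\mu=\eps m$, where $m\in\mathbb R_+^3$ and $\eps\to+0$. To leading order, the amplitudes $\rho_j=|z_j|^2/\eps$ obey, in the time $s=\eps t$, the Lotka--Volterra system
\begin{equation}\label{LV}
\frac{d\rho_j}{ds}=\rho_j\Bigl(m_j-\sum_la_{jl}\rho_l\Bigr),\qquad a_{jl}=\re B_{jl}.
\end{equation}
Let all $a_{jl}$ be positive. The system has a non-zero equilibrium $O_j$ on the $j$-th axis, with the eigenvalues
$$
-m_j,\qquad \lambda_j^u=m_{j+1}-m_j\frac{a_{j+1,j}}{a_{jj}},\qquad -\lambda_j^s=m_{j-1}-m_j\frac{a_{j-1,j}}{a_{jj}}.
$$
We assume that the following holds for each $j$.
\begin{itemize}
\item[(A1)] We have $\lambda_j^u>0$, $\lambda_j^s>0$, $a_{j+1,j}<a_{jj}$, and the unstable separatrix of $O_j$ in the positive quadrant of the plane $\rho_{j+2}=0$ tends to $O_{j+1}$.
\item[(A2)] For some $s_j>0$ and some choice of the origin of time, this separatrix extends holomorphically to the strip $|\im s|\leq s_j$ without the points $\pm is_j$. It tends to $O_j$ and $O_{j+1}$ uniformly in the strip as $\re s\to-\infty$ and $\re s\to+\infty$, respectively. As $s\to\pm is_j$, we have $\rho_j\to\infty$ and $\rho_{j+1}/\rho_j\to0$.
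\end{itemize}
Assumption A1 describes the heteroclinic cycle of May and Leonard \cite{ML}. In Section \ref{sec3} we show that A1 and A2 together are an open condition, and we give explicit examples. Denote
$$
\nu=\min_j\frac{\min(2m_j,\lambda_j^s)}{\lambda_j^u},\qquad
\Theta=\frac{\max_js_j(\omega_j+\omega_{j+1})}{\min_js_j(\omega_j+\omega_{j+1})}.
$$

\begin{theorem}\label{th2}
Let $\omega\in\mathcal W$, let A1 and A2 hold, and let
$$0<\alpha<1-6\sqrt\Theta/\nu .$$
There is $M_0$, depending only on $\alpha,\omega,m,B,D\beta(0)$ and locally bounded in $m$, such that for $M\geq M_0$ the following holds almost surely. For all $\eps$ from a set of lower logarithmic density at least $\alpha$, system \eqref{NF}, \eqref{random} has a solenoid at $\mu=\eps m$. Moreover,

{\rm(1)} the solenoid lies at a distance $O(\sqrt\eps)$ from the origin, and every trajectory whose initial amplitudes $\rho$ belong to a fixed neighborhood of the heteroclinic cycle tends to the solenoid or to one of three saddle periodic orbits;

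{\rm(2)} the top Lyapunov exponent of every trajectory of the solenoid is bounded above and below by positive constant multiples of $\eps^{3/2}\sqrt{\ln(1/\eps)}$.
\end{theorem}

For example, if $a_{jj}=1$, $a_{j,j+1}=3$, $a_{j+1,j}=0.99$, $m=(1,1,1)$, and the frequencies differ by less than a factor of two, then one can take $\alpha=0.95$.

The mechanism is the following. Along the cycle, the three oscillators are excited in turn. While the first gives way to the second, the third one nearly dies out. The remainder $R$ destroys the invariance of the subspace $z_3=0$, so the third oscillator restarts from an exponentially small value $\sum S_ke^{i(k_1\theta_1+k_2\theta_2)}$, where $\theta_j=\arg z_j$. We show that for most $\eps$ a single harmonic dominates this sum. It corresponds to a good approximation $k_1\omega_1+k_2\omega_2\approx\omega_3$, with $|k|$ of order $(\eps\ln(1/\eps))^{-1/2}$. The third oscillator therefore forgets its old phase and acquires the phase $k_1\theta_1+k_2\theta_2+{\rm const}$. After three such steps, the phases have undergone a hyperbolic linear map of the torus.

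The idea of obtaining hyperbolic attractors by passing phases along a heteroclinic cycle is due to Kuznetsov and Pikovsky \cite{KP}, who designed suitable couplings and studied the resulting models numerically. Here the couplings are not designed: the bifurcation selects them from the Taylor series of a typical system. Non-hyperbolic chaos near periodically forced cycles was studied in \cite{AHL,Rod}. Our upper bounds for the harmonics use the flow-box method which goes back to Lazutkin \cite{Laz}, see also \cite{Sau}. The role of best approximations in the splitting with two fast frequencies is known from the Hamiltonian case \cite{DGJS,DGG}. We study their statistics by a flow on a space of lattices, following Dani \cite{Dani}.

\medskip
{\bf Remark 1.} {\it Some families must be excluded: for $R=0$, the heteroclinic cycle itself is the attractor. The theorems do not decide what happens in a particular polynomial system. They are stated in $\mathbb R^6$ because the proof uses analyticity, which a reduction to a center manifold need not preserve.}

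{\bf Remark 2.} {\it The logarithmic density is an average over scales of the ordinary relative volume. Hence, in Theorem \ref{th1}, the upper Lebesgue density at $\mu=0$, relative to $\mathcal C$, is also at least $\alpha$.}
\medskip

Section \ref{sec2} describes the attractors and Section \ref{sec3} deals with system \eqref{LV}. In Section \ref{sec4} we select the values of $\eps$. The splitting is computed in Section \ref{sec5}, and the proofs are completed in Section \ref{sec6}.

\section{Solenoidal attractors}\label{sec2}

Let $\mathbb T^2=\mathbb R^2/2\pi\mathbb Z^2$ and let $D^3$ be the closed unit ball in $\mathbb R^3$. For an integer $2\times2$ matrix $A$, denote by $\mathcal S_A$ the space of sequences $(\vartheta_n)_{n\in\mathbb Z}$ in $\mathbb T^2$ such that $\vartheta_{n+1}=A\vartheta_n$, with the product topology.

\begin{definition}\label{def}
Suppose a flow has a cross-section $\Sigma\cong\mathbb T^2\times D^3$ which the Poincar\'e map $T$ takes into its interior. The union of the trajectories through $\mathcal A=\bigcap_{n\geq0}T^n\Sigma$ is a solenoid if $\mathcal A$ is a uniformly hyperbolic set and $T|_{\mathcal A}$ is topologically conjugate to the shift on $\mathcal S_A$, where $|\det A|\geq2$ and $A$ has no eigenvalues on the unit circle.
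\end{definition}

This shift is topologically mixing, has dense periodic points, and has entropy at least $\ln|\det A|$. By structural stability \cite{KH}, the existence of a solenoid is a $C^1$-open property. A solenoid of a smooth flow carries a unique SRB measure, which describes the statistics of Lebesgue almost every point of the basin \cite{BR}.

\begin{proposition}\label{prop:model}
Let $|\det A|\geq2$. Assume that $A$ has distinct real eigenvalues whose moduli differ from $1$ by at least $\gamma\in(0,1]$, and that its eigenprojections have norms at most $C_0$. Let
$$T(\theta,Y)=(A\theta+\theta_0,\,0)+\varphi(\theta,Y)$$
be a $C^1$-embedding of $\mathbb T^2\times D^3$ into $\mathbb T^2\times\mathbb R^3$. There is $C_1$, depending only on $C_0$, such that $T$ has the properties listed in Definition \ref{def} whenever $\|\varphi\|_{C^1}\leq\gamma/C_1$.
\end{proposition}

\begin{proof}
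We remove $\theta_0$ by a shift of $\theta$. As the norm of a vector, take the maximum of $|Y|$ and of the moduli of the two eigencoordinates of $\theta$. We may assume that $\varphi$ and $D\varphi$ are less than $\gamma/2$ in this norm. Then $T$ maps $\mathbb T^2\times D^3$ into its interior.

Write $v=v^u+v^s$ according to the expanding and contracting subspaces of $A\oplus0$, and let $\bar v=DT\,v$. If $|v^u|\geq|v^s|$, then
$$|\bar v^u|\geq(1+\gamma/2)|v|,\qquad |\bar v^s|\leq(1-\gamma/2)|v| .$$
The second inequality holds for all $v$. So the cone $|v^u|\geq|v^s|$ is invariant and expanded by $DT$, and the complementary cone is invariant and expanded by $DT^{-1}$. This gives the hyperbolicity of $\mathcal A$.

The operator $(v_n)\mapsto(v_{n+1}-(A\oplus0)v_n)$ on bounded two-sided sequences has an inverse of norm at most $1/\gamma$. Hence, for every $(\vartheta_n)\in\mathcal S_A$, the equations
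\begin{equation}\label{shadow}
(u_{n+1}-Au_n,\ Y_{n+1})=\varphi(\vartheta_n+u_n,Y_n)
\end{equation}
have a unique bounded solution with $Y_n\in D^3$, by the contraction principle. It gives an orbit $(\vartheta_n+u_n,Y_n)$ in $\mathcal A$. Conversely, let $(\theta_n,Y_n)$ be an orbit in $\mathcal A$. The linear equations \eqref{shadow} with the right-hand side $\varphi(\theta_n,Y_n)$ determine a unique bounded sequence $u_n$, and $(\theta_n-u_n)\in\mathcal S_A$. By uniqueness, these two correspondences are mutually inverse and commute with the dynamics. Their graphs are closed and the spaces are compact, so they are continuous.
\end{proof}

\section{Heteroclinic cycle of the amplitude system}\label{sec3}

\begin{proposition}\label{prop:open}
Assumptions A1, A2 hold on an open set of $(a_{jl},m)$, and $s_j$ is continuous on this set. Under these assumptions there is $\gamma\in(0,1)$ such that, on the $j$-th separatrix, as $s\to is_j$ within the strip,
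\begin{equation}\label{pole}
\rho_j=\frac1{a_{jj}(s-is_j)}+O(|s-is_j|^{\gamma-1}),\qquad\rho_{j+1}=O(|s-is_j|^{\gamma-1}).
\end{equation}
\end{proposition}

\begin{proof}
Let $j=1$ and $2\gamma=1-a_{21}/a_{11}$. In the variables $U=1/\rho_1$, $V=\rho_2/\rho_1$, system \eqref{LV} on the plane $\rho_3=0$ becomes
$$
\frac{ds}{dU}=\frac1{a_{11}}+O(|U|+|V|),\qquad U\frac{dV}{dU}=V\bigl(2\gamma+O(|U|+|V|)\bigr).
$$
Suppose a solution takes a small value $(U_0,V_0)$, $U_0\neq0$, at $s=s_0$. Integrating the second equation with respect to $\ln U$, we find that $V(U)$ is holomorphic for $0<|U|<10|U_0|$, $|\arg(U/U_0)|<\pi$, and that $V=O(|V_0|\,|U/U_0|^\gamma)$ there. The first equation then gives
$$
s-t_*=\frac U{a_{11}}\Bigl(1+O\bigl((|U_0|+|V_0|)\,|U/U_0|^\gamma\bigr)\Bigr),
$$
where $t_*$ depends continuously on $(U_0,V_0)$ and on the coefficients. We invert this relation in logarithmic variables. It follows that the solution is holomorphic in the sector
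\begin{equation}\label{sector}
0<|s-t_*|<5|s_0-t_*|,\qquad\Bigl|\arg\frac{s-t_*}{s_0-t_*}\Bigr|<\frac{3\pi}4,
\end{equation}
and satisfies \eqref{pole} there, with $t_*$ in place of $is_1$.

Apply this to the separatrix, with $s_0=i(s_1-\delta)$ and $\delta$ small. By A2, we have $U_0=-i\delta a_{11}(1+o(1))$, so $t_*=is_1+o(\delta)$. If $\im t_*>s_1$, then the solution is finite at $is_1$, which contradicts A2. Thus, $t_*$ is a singular point in the closed strip, and so $t_*=is_1$. This proves \eqref{pole}.

Assumption A1 is open because $O_2$ is a sink in the plane $\rho_3=0$. Near $O_1$, the separatrix is a convergent power series in $e^{\lambda_1^us}$ which depends continuously on the coefficients. Therefore, after a small change of the coefficients, the separatrix is holomorphic and close to the old one in a slightly wider strip without the $\delta/2$-neighborhoods of $\pm is_1$. It still tends to $O_1$ and $O_2$ at the ends. The new sector \eqref{sector} and its conjugate cover the remaining part of the strip $|\im s|\leq\im t_*$, except for their vertices. So A2 holds with $s_1=\im t_*$.
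\end{proof}

\begin{proposition}\label{prop:example}
Let $n,b\geq2$ be integers, and let
$$m_j=1,\qquad a_{jj}=1,\qquad a_{j,j+1}=1+b,\qquad a_{j+1,j}=1-1/n .$$
Then A1 and A2 hold, $s_1=s_2=s_3$, and $\nu=2n$.
\end{proposition}

\begin{proof}
We have $\lambda_j^u=1/n$ and $\lambda_j^s=b$, and it is enough to consider $j=1$. The function
$$Q(x)=b\int_x^1(1-v^b)^{n-1}v^{-2}\,dv$$
decreases from $+\infty$ to $0$ on $(0,1)$. Define $x(s)$ by $Q(x(s))=e^s$ and put
\begin{equation}\label{explicit}
\rho_1=\frac{n\,e^sx^{b+1}}{(1-x^b)^n},\qquad\rho_2=\frac{e^sx}{b\,(1-x^b)^{n-1}}.
\end{equation}
Then $(\ln x)'=-\rho_2$ and $(\ln(1-x^b))'=\rho_1/n$, which shows that \eqref{explicit} solves \eqref{LV}. For large negative $\re s$, the function $x$ is a convergent series in $e^{s/n}$, and $(1-x^b)^n\sim ne^s$. For large positive $\re s$, it is a convergent series in $e^{-s}$, and $x\sim be^{-s}$. Hence, the solution goes from $O_1$ to $O_2$, uniformly for bounded $\im s$.

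The function $Q$ is rational, with poles at $0$ and $\infty$. Namely, $Q(x)=x^{-1}\hat Q(x^b)-\hat Q(1)$, where $\hat Q$ is a polynomial of degree $n-1$ and
$$\hat Q(1)=-(n-1)!\Big/\prod_{l=0}^{n-1}(l-1/b)\neq0 .$$
The finite critical points of $Q$ are the $b$-th roots of unity $x_0$, and the critical values are $\hat Q(1)(x_0^{-1}-1)$. The non-zero critical values lie on a circle through the origin, so they have different arguments. The function $x(s)$ can only be singular where $e^s$ is such a value. There are finitely many such points in each horizontal strip, and at most one on each horizontal line.

The function $x(s)$ is not entire. Otherwise, join $1/2$ to a critical point $x_0\neq1$ by a path which avoids the zeros, the poles, and the other critical points of $Q$. Along the corresponding path $s=\ln Q$, the function $x(s)$ would arrive at $x_0$. This is impossible, since $Q'(x)x'=e^s\neq0$.

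Thus, there is a maximal strip of analyticity $|\im s|<s_1$, with exactly one singular point on each boundary line. At these two conjugate points, $x$ tends to a critical point of $Q$, so $x^b\to1$. By \eqref{explicit}, $\rho_1\to\infty$ and $\rho_2/\rho_1\to0$.
\end{proof}

\section{Dominant harmonics}\label{sec4}

From now on, $\ell=\ln(1/\eps)$ and $\Omega_j=\omega_j/\eps$. For $k\in\mathbb Z^2$, put
\begin{equation}\label{weights}
\xi_j(k)=k_1\Omega_j+k_2\Omega_{j+1}-\Omega_{j+2},\qquad L_j(k)=\tfrac12|k|\,\ell+s_j|\xi_j(k)| .
\end{equation}
As we will see, $e^{-L_j(k)}$ is the expected size of the $k$-th harmonic in the splitting of the $j$-th connection. Given $\eta\in(0,1]$, we call $\eps$ \emph{$\eta$-regular} if there are vectors $k^j=(p_j,q_j)\in\mathbb Z^2$, $j=1,2,3$, such that, with $L_j=L_j(k^j)$,
\begin{itemize}
\item[(B1)] the numbers $|k^j|\ell$ and $|\xi_j(k^j)|$ lie between $\eta\sqrt{\ell/\eps}$ and $\eta^{-1}\sqrt{\ell/\eps}$;
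\item[(B2)] $L_j(k)\geq(1+\eta)L_j$ for all $k\neq k^j$;
\item[(B3)] $(1+\eta)\max_jL_j\leq\nu\min_jL_j$;
\item[(B4)] the matrix $\Xi=\begin{pmatrix}p_1&q_1&-1\\-1&p_2&q_2\\q_3&-1&p_3\end{pmatrix}$ is non-degenerate.
\end{itemize}
We write $f\asymp g$ if $f/g$ stays between two positive constants as $\eps\to0$. Condition B1 implies
\begin{equation}\label{orders}
|\Xi\omega|=O(\sqrt{\eps\ell}),\quad|p_j|\asymp|q_j|\asymp\frac1{\sqrt{\eps\ell}},\quad\frac{q_j}{p_j}\to-\frac{\omega_j}{\omega_{j+1}},\quad L_j\asymp|k^j|\ell\asymp\sqrt{\ell/\eps}.
\end{equation}

\begin{proposition}\label{prop:regular}
There is a full-measure set $\mathcal W\subset\mathbb R^3_+$ of rationally independent vectors such that, for $\omega\in\mathcal W$ and $\alpha<1-6\sqrt\Theta/\nu$, the $\eta$-regular values of $\eps$ have lower logarithmic density at least $\alpha$ for some $\eta>0$. The same $\eta$ serves for all nearby values of $s_j$ and $\nu$.
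\end{proposition}

\begin{proof}
We start with B1--B3. Consider the space $ASL_2(\mathbb R)/ASL_2(\mathbb Z)$ of translates of unimodular lattices in $\mathbb R^2$, with the Haar probability measure. We use two known facts. First, the flow $\phi_\tau={\rm diag}(e^{-\tau},e^\tau)$ on this space is ergodic (see, e.g., \cite{APT}). Second, the number of points of a random affine lattice in a set of area $V$ has mean $V$ and variance $V$ \cite{Ath}. So the lattice meets the set with probability at most $V$, and misses it with probability at most $1/V$.

The lattices
$$\mathcal Z_{x,y}=\{(p,\ px+q-y):\ (p,q)\in\mathbb Z^2\}$$
form an orbit of the unstable subgroup of $\phi_\tau$. Equidistribution of a forward orbit is preserved by the stable and the diagonal subgroups. By the Birkhoff and Fubini theorems, the forward orbit of $\mathcal Z_{x,y}$ is therefore equidistributed for almost all $(x,y)$. We require this for the three pairs $x=\omega_j/\omega_{j+1}$, $y=\omega_{j+2}/\omega_{j+1}$.

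Let $k=(p,q)$ and $\Delta=px+q-y$. Then $\xi_j(k)=\omega_{j+1}\Delta/\eps$ and $|k|=(1+x)|p|+O(1+|\Delta|)$. Hence, uniformly in $k$,
\begin{equation}\label{lattice}
L_j(k)=(1+o(1))\sqrt{\frac{s_j(\omega_j+\omega_{j+1})\,\ell}{2\eps}}\ \bigl\|\phi_\tau(p,\Delta)\bigr\|_1+O(\ell),\qquad e^{2\tau}=\frac{2s_j\omega_{j+1}}{(1+x)\eps\ell}.
\end{equation}
Since $d\tau/d\ell\to1/2$, the logarithmic density in $\eps$ equals the density in $\tau$.

Choose $\varkappa>\sqrt\Theta/\nu$ with $1-6\varkappa>\alpha$. Let $\mathcal G$ be the open set of lattices having a point $u=(u_1,u_2)$ such that
$$
\varkappa<2\|u\|_1^2<1/\varkappa,\qquad\min(|u_1|,|u_2|)>\eta_0,
$$
and all other points have norm greater than $(1+\eta_0)\|u\|_1$. Almost every lattice has a unique shortest point, and this point is not on the axes. A ball of radius $r$ has area $2r^2$. So the measure of $\mathcal G$ has a limit at least $1-2\varkappa$ as $\eta_0\to0$. Fix $\eta_0$ for which this measure exceeds $1-(1-\alpha)/3$.

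By equidistribution, all three lattices $\phi_\tau\mathcal Z_{x,y}$ belong to $\mathcal G$ for a set of $\eps$ of lower logarithmic density at least $\alpha$. For such $\eps$, let $k^j$ correspond to the shortest points. By \eqref{lattice}, $\max L_j/\min L_j\leq(1+o(1))\sqrt\Theta/\varkappa$, and B1--B3 hold for a small fixed $\eta$ and all small $\eps$ from this set. The choice of $\eta$ is locally uniform in $s_j$ and $\nu$.

It remains to show that, for almost all $\omega$, condition B1 implies B4 when $\eps$ is small. We claim that there are $O(n^3\ln n)$ degenerate matrices $\Xi$ with $2\leq|p_j|,|q_j|\leq n$. Such a matrix has rank two. Its adjugate is a non-zero integer multiple of $uv^{\top}$, where $u$, $v$ are primitive integer vectors with $\Xi u=0$, $\Xi^\top v=0$. So $\|u\|_\infty\|v\|_\infty\leq2n^2$, and one of the two norms is at most $2n$. The cases are symmetric, since each equation of either system expresses one coordinate as an integer combination of the other two. Let $\|u\|_\infty\leq2n$. The equation $p_ju_j+q_ju_{j+1}=u_{j+2}$ shows that $u_j$ and $u_{j+1}$ are coprime. For a given $u$, it has at most $4n/\max(|u_j|,|u_{j+1}|)$ admissible solutions $(p_j,q_j)$. Hence, the number of matrices is at most a constant times
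$$
\sum_{|u_1|\leq|u_2|\leq|u_3|\leq2n,\ u_2\neq0}\frac{n^3}{|u_2|\,|u_3|^2}=O(n^3\ln n).
$$

Fix $C>0$ and a bounded set of vectors $\omega$. If $|p_j|,|q_j|\geq n/C$, then $\Xi$ has a $2\times2$ minor of order $n^2$. So the inequality $|\Xi\omega|\leq C/n$ holds on a set of measure $O(n^{-4})$. The union of these sets over the degenerate matrices has measure $O(n^{-1}\ln n)$, which is summable over $n=2,4,8,\dots$ By the Borel--Cantelli lemma, almost every $\omega$ belongs to finitely many of these unions, for every integer $C$. In view of \eqref{orders}, this gives B4.
\end{proof}

The phase map will be given by the matrix
\begin{equation}\label{matrix}
A=A_3A_2A_1,\qquad A_j=\begin{pmatrix}0&1\\p_j&q_j\end{pmatrix}.
\end{equation}

\begin{lemma}\label{lem:matrix}
For small $\eta$-regular $\eps$, the eigenvalues $\Lambda_1,\Lambda_2$ of $A$ are real, the eigenprojections are uniformly bounded, and
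$$|\Lambda_1|\asymp\|A\|\asymp|\det A|\asymp(\eps\ell)^{-3/2},\qquad\Lambda_2=1+o(1),\qquad|\Lambda_2-1|\geq\eps^2 .$$
\end{lemma}

\begin{proof}
We have $\det A=-p_1p_2p_3$ and ${\rm tr}\,A=q_1q_2q_3+p_1q_2+p_2q_3+p_3q_1$. By \eqref{orders}, $|\det A|\asymp(\eps\ell)^{-3/2}$, $\|A\|=O(|\det A|)$, and ${\rm tr}\,A/\det A\to1$. Thus, the eigenvalues are real, $\Lambda_1\sim\det A$, $\Lambda_2\to1$, and the projection $(A-\Lambda_2)/(\Lambda_1-\Lambda_2)$ is bounded. Finally,
$$(1-\Lambda_1)(1-\Lambda_2)=1-{\rm tr}\,A+\det A=-\det\Xi$$
is a non-zero integer, so $|\Lambda_2-1|\geq|\Lambda_1-1|^{-1}\geq\eps^2$.
\end{proof}

\section{Splitting of the heteroclinic connections}\label{sec5}

Fix $m$ satisfying A1 and A2, fix $\eta\in(0,1]$, and let $\eta_1=\eta/10$. After the scaling $\mu=\eps m$, $z=\sqrt\eps\,w$, $t_{new}=\eps t$, system \eqref{NF} takes the form
\begin{equation}\label{scaled}
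\dot w_j=\bigl(i\Omega_j+g_j(\rho)\bigr)w_j+\eps^{-3/2}R_j(\sqrt\eps\,w,\sqrt\eps\,w^*,\eps m),\qquad\rho_l=w_lw_l^*.
\end{equation}
Here $R$ includes the terms \eqref{random}, and
$$g_j(\rho)=\tfrac12\Bigl(m_j+iD\beta_j(0)m-\sum_lB_{jl}\rho_l\Bigr)+O(\eps)$$
is a polynomial. Denote this vector field by $X$, and the same field without $R$ by $X^0$. We treat $w$ and $w^*$ as independent complex variables and call a point real if they are conjugate. The polynomial $g_j^*$ has the coefficients conjugate to those of $g_j$.

For $\theta\in\mathbb C^3$, let $\Rot_\theta$ multiply $w_j$ by $e^{i\theta_j}$ and $w_j^*$ by $e^{-i\theta_j}$. This map preserves $X^0$. Near a point $\Rot_\theta v$, all distances and estimates refer to the \emph{rotated frame}, i.e., to the variable $\Rot_\theta^{-1}w$. Put
$$\sigma=\tfrac12(1-\eta_1)\ell .$$
If $|\im\theta_j|\leq\sigma+O(1)$ and $|v|=O(\sqrt\ell)$, then $|z|=O(\eps^{\eta_1/2}\sqrt\ell)$ at the point $\Rot_\theta v$. Hence, in the rotated frame,
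\begin{equation}\label{small}
X-X^0=O\Bigl(\eps^{-2}\bigl(\eps^{\eta_1/2}\sqrt\ell\bigr)^{M+1}\Bigr)=O(\eps^N).
\end{equation}

We use the following convention. The letter $N$ denotes an exponent which tends to infinity with $M$; it may decrease from line to line by an amount independent of $M$. The exponents $C$ in $\eps^{\pm C}$ do not depend on $M$, so $\eps^{-C}O(\eps^N)=O(\eps^N)$. Constant factors may depend on $M$. All estimates hold for small $\eps$, uniformly in the coefficients $c_{j,k}$.

\begin{lemma}\label{lem:local}
Write $w_j=re^{i\psi}$, $w_j^*=re^{-i\psi}$. The field $X$ has a saddle periodic orbit $P_j$ near the circle which corresponds to $O_j$. Its local invariant manifolds are graphs
$$
\begin{aligned}
W^u_{loc}(P_j):&\quad(r,w_{j-1},w_{j-1}^*)=h^u(\psi,w_{j+1},w_{j+1}^*),\\
W^s_{loc}(P_j):&\quad(w_{j+1},w_{j+1}^*)=h^s(\psi,r,w_{j-1},w_{j-1}^*).
\end{aligned}
$$
They continue analytically to the images of a fixed complex neighborhood of the circle under all $\Rot_\theta$ with $|\im\theta_l|\leq\sigma+O(1)$. There they are $O(\eps^N)$-close to the corresponding graphs for $X^0$.

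Let two fields of the form \eqref{scaled} differ by at most $\Delta$ at the real points near $P_j$ with $|w_{j+1}|\leq\varrho$, where $\varrho\geq\eps^C$. Then their functions $h^u$ differ by $O(\Delta)$ for real arguments with $|w_{j+1}|\leq\varrho$. The same is true for $h^s$, with $w_{j-1}$ in place of $w_{j+1}$.
\end{lemma}

\begin{proof}
Let $j=1$. Introduce a new real time $\tau$ and new variables $u_l$, $u_l^*$, $l=2,3$, by
$$\psi=\theta_1+\Omega_1\tau,\qquad w_l=e^{i(\theta_l+\Omega_l\tau)}u_l,\qquad w_l^*=e^{-i(\theta_l+\Omega_l\tau)}u_l^* .$$
With $\hat g=(g_1-g_1^*)/2i$, the field $X^0$ gives
$$
\frac{dr}{d\tau}=\frac{g_1+g_1^*}{2(1+\eps\hat g/\omega_1)}\,r,\qquad\frac{du_l}{d\tau}=\frac{g_l-i\hat g\,\omega_l/\omega_1}{1+\eps\hat g/\omega_1}\,u_l,
$$
and the conjugate equations for $u_l^*$. This autonomous system is regular at $\eps=0$ and has a hyperbolic equilibrium corresponding to $O_1$. By \eqref{small}, the field $X$ adds a non-autonomous term which is $O(\eps^N)$ for all real $\tau$ and is holomorphic in $(r,u,u^*,\theta)$.

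The solutions which stay in a small fixed polydisc for $\tau\leq0$, or for $\tau\geq0$, are the fixed points of the usual Perron integral operator. This operator is a contraction, uniformly in $\eps$ and $\theta$. So the initial values of these solutions form graphs which are holomorphic in all variables, including $\theta$, and are $O(\eps^N)$-close to the unperturbed ones. For real data, they are the local manifolds of the unique solution which stays in the polydisc for all $\tau$. This solution is $P_1$.

On the real manifold $W^u_{loc}(P_1)$ we have $d|w_2|/d\tau\geq C^{-1}|w_2|-O(\eps^N)$. So the backward trajectories starting with $|w_2|\leq\varrho$ stay in this set. The fixed point of the Perron operator for one field is therefore fixed, up to $O(\Delta)$, by the operator for the other field. This gives the claim for $h^u$. The argument for $h^s$ is the same.
\end{proof}

Near $P_j$, take the real cross-section $\Sigma_j=\{|w_{j+1}|=d\}$, where $d>0$ is small and independent of $\eps$. We use on it the coordinates
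\begin{equation}\label{coords}
\theta=(\arg w_j,\arg w_{j+1})\in\mathbb T^2,\qquad y=(r,w_{j-1})-h^u\in\mathbb R\times\mathbb C .
\end{equation}
The flight time from $\Sigma_j$ to a neighborhood of $P_{j+1}$ is bounded. Hence, in a fixed real neighborhood of the part of the connection between $\Sigma_j$ and $P_{j+1}$, the manifold $W^s(P_{j+1})$ has the equation $\zeta=0$, where
\begin{equation}\label{zeta}
\zeta=w_{j+2}-h(w_j,w_j^*,w_{j+1},w_{j+1}^*),\qquad h=O(\eps^N).
\end{equation}
The estimate also holds for the derivatives of $h$, by analyticity. The \emph{splitting function} $f_j(\theta)$ is the value of $\zeta$ at the point $(\theta,y=0)$ of $\Sigma_j$.

\begin{theorem}\label{th:split}
Let $M$ be sufficiently large, and let $\eps$ be small and $\eta$-regular. Then, with probability at least $1-12\eps^2$,
\begin{equation}\label{event}
\min_\theta|f_j(\theta)|\geq e^{-(1+\eta_1)L_j},\qquad j=1,2,3.
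\end{equation}
Whenever \eqref{event} holds, there are constants $\hat S_j=O(e^{-(1-\eta_1)L_j})$ such that
\begin{equation}\label{single}
f_j(\theta)=\hat S_j\,e^{ik^j\cdot\theta}\bigl(1+O(\eps^N)\bigr),
\end{equation}
where the error term is estimated in the $C^1$-norm.
\end{theorem}

The rest of the section is the proof. We take $j=1$, write $\xi(k)$ and $L(k)$ for $\xi_1(k)$ and $L_1(k)$, and use only the rotations $\Rot_\theta$ with $\theta=(\theta_1,\theta_2)$, $\theta_3=0$. Let
$$\mathcal D=\Bigl\{|\re s|\leq2H\ell,\ \ |\im s|\leq s_1-\frac1{H\ell}\Bigr\},$$
where $H$ is a large constant, chosen below independently of $M$. We work with $s\in\mathcal D$ and $|\im\theta_{1,2}|\leq\sigma$. The intermediate constructions are made on domains which are larger by $O(\ell^{-2})$ in $s$ and by $O(1)$ in $\theta$, so Cauchy estimates are available.

We first describe the unperturbed connection. The amplitude system $\dot\rho_j=(g_j+g_j^*)\rho_j$ of $X^0$ is a polynomial $O(\eps)$-perturbation of \eqref{LV}. Its separatrix $\rho^0(s)$ is holomorphic in the strip $|\im s|\leq s_1-1/(2H\ell)$ and is $O(\sqrt\eps)$-close there to the separatrix of \eqref{LV}. Indeed, for large $|\re s|$ this follows from the hyperbolicity of $O_1$ and $O_2$. For bounded $\re s$, we use the Gronwall inequality along horizontal lines. By \eqref{pole}, $|\rho|=O(\ell)$ and $\int|\rho|\,|ds|=O(\ln\ell)$ there, so the error is $\eps$ times a power of $\ell$.

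Let $w^0(s)$ be a solution of $\dot w_j=g_j(\rho^0)w_j$, $\dot w_j^*=g_j^*(\rho^0)w_j^*$ which is real for real $s$ and satisfies $w_jw_j^*=\rho_j^0$, $w_3=w_3^*=0$. Then $t\mapsto\Rot_{\theta+\Omega t}\,w^0(s+t)$ is a trajectory of $X^0$. Put
$$G(s)=\int_0^sg_3(\rho^0)\,ds,\qquad G^*(s)=\int_0^sg_3^*(\rho^0)\,ds .$$
By \eqref{pole}, near $\pm is_1$ the function $g_j-g_j^*$ is a simple pole with a purely imaginary residue, plus an integrable term. Integrating vertically from the real axis, we obtain
\begin{equation}\label{ratio}
|w_j^0|\asymp|w_j^{0*}|\asymp|\rho_j^0|^{1/2}=O(\sqrt\ell),\qquad j=1,2.
\end{equation}
For $|\re s|=O(\ell)$, these quantities and $|e^{\pm G}|$, $|e^{\pm G^*}|$ lie between $\eps^C$ and $\eps^{-C}$. Also, for some $\lambda>0$ independent of $H$ and $M$,
\begin{equation}\label{tails}
w_2^0=O(\eps^{\lambda H})\ \text{ for }\re s\leq-H\ell,\qquad w_1^0=O(\eps^{\lambda H})\ \text{ for }\re s\geq H\ell .
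\end{equation}

The fast rotation in \eqref{scaled} is an isometry for real times. The derivative of the rest of $X^0$, integrated along one of the above trajectories over a time $O(\ell)$, is $O(\ell)$. So \eqref{small} and the Gronwall inequality give the following property.
\begin{itemize}
\item[$(*)$] For real $t=O(\ell)$, the time-$t$ maps of $X$ and $X^0$ are defined in the $\eps^C$-neighborhood of $\Rot_\theta w^0(s)$ and differ by $O(\eps^N)$. Their derivatives and the inverses of the derivatives are $O(\eps^{-C})$.
\end{itemize}

Next, we solve a transport equation. For functions $f=\sum f_k(s)e^{ik\cdot\theta}$, we use the norm $\|f\|=\sum_ke^{\sigma|k|}\sup_{\mathcal D}|f_k|$. It is submultiplicative, and it is controlled by the supremum of $|f|$ over $|\im\theta_{1,2}|\leq\sigma+1$. Let
$$\partial=\partial_s+\Omega_1\partial_{\theta_1}+\Omega_2\partial_{\theta_2}.$$
For any real $\varpi$, the equation $(\partial+i\varpi)u=f$ has the solution
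\begin{equation}\label{inverse}
u_k(s)=\int_{s_k}^se^{i\varpi_k(s'-s)}f_k(s')\,ds',\qquad\varpi_k=k_1\Omega_1+k_2\Omega_2+\varpi .
\end{equation}
Here $s_k$ is the midpoint of the upper side of $\mathcal D$ if $\varpi_k>0$, the midpoint of the lower side if $\varpi_k<0$, and the center if $\varpi_k=0$. The exponential has modulus at most $1$ on the segment of integration. Hence, $\|u\|=O(\ell)\|f\|$. Formula \eqref{inverse} is compatible with complex conjugation, so the constructions below respect reality.

\begin{lemma}\label{lem:param}
The manifold $W^u(P_1)$ has a holomorphic parametrization $\Gamma(s,\theta)$, defined for $s\in\mathcal D$, $|\im\theta_{1,2}|\leq\sigma$ and real for real arguments, such that
$$\partial\Gamma=X(\Gamma),\qquad\Rot_\theta^{-1}\Gamma(s,\theta)=w^0(s)+O(\eps^N).$$
The function $h$ in \eqref{zeta} and its conjugate continue analytically to the $\eps^C$-neighborhoods of the points $\Rot_\theta w^0(s)$, and remain $O(\eps^N)$.
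\end{lemma}

\begin{proof}
Put $t_1=3H\ell$. For $s\in\mathcal D-t_1$, let $\tilde\Gamma(s,\theta)$ be the point of $W^u_{loc}(P_1)$ with the same coordinates $(\psi,w_2,w_2^*)$ as $\Rot_\theta w^0(s)$. The inverse derivative of the map $(s,\theta)\mapsto(\psi,w_2,w_2^*)$ is $O(\eps^{-C})$. By Lemma \ref{lem:local} and \eqref{small}, the restriction of $X$ to the manifold is thus $\partial+v$ in the coordinates $(s,\theta)$, where $v=O(\eps^N)$.

The change of coordinates ${\rm id}+u$ removes $v$ if $\partial u=v\circ({\rm id}+u)$. Expand the right-hand side in the Taylor series in $u$ and apply Cauchy estimates. We see that its norm and its Lipschitz constant are $O(\eps^N)$ on the ball $\|u\|\leq\eps$. By \eqref{inverse}, applied on $\mathcal D-t_1$, and the contraction principle, there is a solution $u=O(\eps^N)$. Define $\Gamma(s,\theta)$ as the image of the point $\tilde\Gamma\circ({\rm id}+u)(s-t_1,\theta-\Omega t_1)$ under the time-$t_1$ map of $X$. The required estimate follows from $(*)$.

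Similarly, the time-$t_1$ map takes a neighborhood of $\Rot_\theta w^0(s)$ into the domain where Lemma \ref{lem:local} describes $W^s_{loc}(P_2)$. For $X^0$, the preimage of this manifold is $w_3=w_3^*=0$. By $(*)$ and the implicit function theorem, for $X$ it is a graph of size $O(\eps^N)$ over this subspace.
\end{proof}

Now we estimate all harmonics from above. The field $X$ is tangent to the manifold $\zeta=\zeta^*=0$. Therefore, the function $\dot\zeta-(i\Omega_3+g_3(\rho))\zeta=O(\eps^N)$ vanishes on this manifold, and
\begin{equation}\label{zetadot}
\dot\zeta=\bigl(i\Omega_3+g_3(\rho)\bigr)\zeta+O(\eps^N)\,\zeta+O(\eps^N)\,\zeta^*,
\end{equation}
with holomorphic coefficients. Hence, the vector $Z=(e^{-G}\zeta\circ\Gamma,\ e^{-G^*}\zeta^*\circ\Gamma)$ satisfies a linear equation
\begin{equation}\label{linear}
\partial Z=\bigl(\mathsf J+\mathsf b(s,\theta)\bigr)Z,\qquad\mathsf J={\rm diag}(i\Omega_3,-i\Omega_3),\qquad\|\mathsf b\|=O(\eps^N).
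\end{equation}
By \eqref{inverse} and the contraction principle, the matrix equation $\partial U-[\mathsf J,U]=\mathsf b\,(1+U)$ has a solution $U=O(\eps^N)$. The components of the vector $(E,E^*)=(1+U)^{-1}Z$ are conjugate for real arguments, and $\partial E=i\Omega_3E$. Thus,
$$E=\sum_kS_k\,e^{i(k\cdot\theta-\xi(k)s)}$$
with constant $S_k$. Since $Z=O(\eps^N)$, we have $\|E\|\leq1$. Evaluating the $k$-th coefficient on the upper or the lower side of $\mathcal D$, we get
\begin{equation}\label{upper}
|S_k|\leq\exp\Bigl(-\sigma|k|-\Bigl(s_1-\frac1{H\ell}\Bigr)|\xi(k)|\Bigr)\leq e^{-(1-\eta_1)L(k)}.
\end{equation}

From now on, $k=k^1$, $\xi=\xi(k)$, $L=L(k)$, and $S=S_k$. By B2, for every $k'\neq k$,
$$(1-\eta_1)L(k')\geq(1-2\eta_1)(1+10\eta_1)L+\eta_1L(k')\geq(1+6\eta_1)L+\tfrac12\eta_1|k'|\ell .$$
So the sum of all other harmonics is $O(e^{-(1+5\eta_1)L})$ for real arguments, together with its first derivatives. We conclude that, for real $(s,\theta)$ and in the $C^1$-norm,
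\begin{equation}\label{main}
e^{-G(s)}\zeta(\Gamma(s,\theta))=S\,e^{i(k\cdot\theta-\xi s)}+O\bigl(\eps^N|S|+e^{-(1+5\eta_1)L}\bigr).
\end{equation}

It remains to bound $|S|$ from below. We do this by following the dependence of $S$ on the single coefficient $c_{1,k}$. It is governed by a Melnikov integral with the integrand $e^{\Psi(s)+i\xi s}$, where
$$e^{\Psi(s)}=e^{-G(s)}\,w_1^0(s)^{[k_1]}\,w_2^0(s)^{[k_2]}.$$

\begin{lemma}\label{lem:laplace}
For large $H$, there is a horizontal segment $\Pi\subset\mathcal D$ from $\re s=-H\ell$ to $\re s=H\ell$, with $\xi\im s>0$, such that $I=\int_\Pi e^{\Psi+i\xi s}ds$ satisfies
$$|I|\geq\eps\,e^{-s_1|\xi|},\qquad\int_\Pi\bigl|e^{\Psi+i\xi s}\bigr|\,|ds|=O(|I|).$$
\end{lemma}

\begin{proof}
Let $\xi>0$; in the other case we use the singularity $-is_1$. By \eqref{pole}, for $s\in\mathcal D$ with $|s-is_1|\leq d_0$, where $d_0$ is small and fixed,
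\begin{equation}\label{psi}
\Psi'(s)=-\frac K{s-is_1}+O\bigl(|k|\,|s-is_1|^{\gamma-1}\bigr).
\end{equation}
Here $K=O(|k|)$ and
$$\kappa:=\re K=\frac{|k_1|a_{11}+|k_2|a_{21}-a_{31}}{2a_{11}}\asymp|k| .$$
By B1, $\kappa\to\infty$ and $\xi/\kappa\asymp\ell$. Write $K/\kappa=1+iu_0$ and substitute $s=is_1-iv\kappa/\xi$. For large $H$, the points with $\re v\geq1/2$ and $|s-is_1|\leq d_0$ belong to $\mathcal D$. At these points,
$$
\Psi+i\xi s={\rm const}+\kappa\,\Phi(v),\qquad\Phi(v)=v-(1+iu_0)\ln v+O\bigl(|v\kappa/\xi|^\gamma\bigr).
$$
The last term is holomorphic and bounded, and it tends to zero on compact sets.

Without this term, $\Phi$ has a non-degenerate critical point $v=1+iu_0$. On the line $v=1+iu$, its real part equals $1-\frac12\ln(1+u^2)+u_0\arctan u$. This function has a unique maximum, at $u=u_0$; the maximum is non-degenerate, and the function tends to $-\infty$ as $|u|\to\infty$. Since $u_0$ is bounded, the full function $\Phi$ has a critical point $v_1=1+iu_0+o(1)$. On the line $\re v=\re v_1$, the real part of $\Phi$ has a uniformly non-degenerate maximum at $v_1$. Outside any fixed neighborhood of $v_1$, it is smaller than this maximum by a positive constant. Let $\Pi$ be the segment which corresponds to this line.

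On the part of $\Pi$ with $|s-is_1|\geq d_0$, we have $\re\Psi\leq C|k|$. On the other hand, $\re\Psi=O(|k|)$ at $s=i(s_1-d_0)$. Integrating \eqref{psi} from this point, we get $\re\Psi\geq\kappa\ln(\xi/\kappa)-C|k|$ at $v_1$. Since $\xi/\kappa\to\infty$, the distant part of $\Pi$ is negligible. By the Laplace method, both $|I|$ and the integral of the modulus are comparable to $\sqrt\kappa/\xi$ times the value of $|e^{\Psi+i\xi s}|$ at $v_1$. This value is at least $e^{-s_1\xi}$, and $\sqrt\kappa/\xi\gg\eps$.
\end{proof}

By \eqref{orders} and \eqref{tails}, we can also take $H$ so large that
\begin{equation}\label{ends}
\bigl|w_1^{[k_1]}w_2^{[k_2]}\bigr|\leq e^{-4L}
\end{equation}
whenever one of the pairs $(w_1,w_1^*)$, $(w_2,w_2^*)$ is $O(\eps^{\lambda H})$ and the other is $O(1)$. This fixes $H$.

\begin{lemma}\label{lem:response}
Fix all coefficients in \eqref{random} except for $c=c_{1,k}$, and denote the corresponding value of $S$ by $S(c)$. Then, with $D=\eps^{(|k|-3)/2}I$,
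\begin{equation}\label{response}
S(c)=S(0)+cD+O\Bigl(\eps^N\bigl(|S(0)|+|cD|\bigr)+e^{-(1+5\eta_1)L}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
We mark the dependence on $c$ by a subscript. The field $X_c$ differs from $X_{c=0}$ by the term $c\,\eps^{(|k|-3)/2}w_1^{[k_1]}w_2^{[k_2]}$ in the equation for $w_3$, and by the conjugate term in the equation for $w_3^*$. We compare the unstable manifold for the given $c$ with the stable manifold for $c=0$. Namely, let
$$\tilde Z=(e^{-G}\zeta_0\circ\Gamma_c,\ e^{-G^*}\zeta_0^*\circ\Gamma_c).$$
This vector satisfies an equation of the form \eqref{linear}, with an inhomogeneity coming from the two added terms. Remove the matrix $\mathsf b$ from this equation as before, and let $\tilde E$ be the first component of $(1+U)^{-1}\tilde Z$. Since $|k|\leq1/\eps$ and $|w^0_{1,2}|\geq\eps^C$, Lemma \ref{lem:param} gives
$$
(\partial-i\Omega_3)\tilde E=\eps^{(|k|-3)/2}\Bigl(c\,e^{\Psi+ik\cdot\theta}\bigl(1+O(\eps^N)\bigr)+c^*e^{\Psi^*-ik\cdot\theta}\,O(\eps^N)\Bigr).
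$$
Here $e^{\Psi^*}=e^{-G^*}(w_1^0)^{[-k_1]}(w_2^0)^{[-k_2]}$, and $|e^{\Psi^*}|\leq e^{C|k|}|e^\Psi|$ by \eqref{ratio}.

Let $u(s)$ be the $k$-th Fourier coefficient of $\tilde E$ multiplied by $e^{i\xi s}$. The contribution of the second term to this coefficient gains the factor $e^{-2\sigma|k|}$, so it is negligible. Thus, in $\mathcal D$,
$$u'(s)=c\,\eps^{(|k|-3)/2}e^{\Psi+i\xi s}\bigl(1+O(\eps^N)\bigr).$$
Integrate from $-H\ell$ to $H\ell$ along $\Pi$ and two vertical segments. The vertical segments are estimated by \eqref{ends}. By Lemma \ref{lem:laplace},
\begin{equation}\label{jump}
u(H\ell)-u(-H\ell)=cD\bigl(1+O(\eps^N)\bigr)+O(e^{-3L}).
\end{equation}

Let us identify the two boundary values. For real $\theta$, the point $\Gamma_c(H\ell,\theta)$ lies near $P_2$ and has $w_1=O(\eps^{\lambda H})$. By \eqref{ends} and Lemma \ref{lem:local}, $\zeta_0-\zeta_c=O(e^{-4L})$ at this point. So formula \eqref{main} for $X_c$ yields
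$$u(H\ell)=S(c)+O\bigl(\eps^N|S(c)|+e^{-(1+5\eta_1)L}\bigr).$$
For the same reason, $\Gamma_c(-H\ell,\theta)$ is $O(e^{-4L})$-close to the point $\Gamma_0(s',\theta')$ which has the same coordinates $(\psi,w_2)$. By Lemma \ref{lem:param}, $(s',\theta')=(-H\ell,\theta)+O(\eps^N)$. Since $|k|,|\xi|\leq1/\eps$, formula \eqref{main} for $c=0$ yields
$$u(-H\ell)=S(0)+O\bigl(\eps^N|S(0)|+e^{-(1+5\eta_1)L}\bigr).$$
Substituting these values in \eqref{jump}, we obtain \eqref{response}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:split}]
For small $\eps$ we have $|k|>M$, so $c$ is uniformly distributed in the disc of radius $\varrho=r_0^{|k|}$. By Lemma \ref{lem:laplace}, $|D|\geq e^{-L}$. Since $|k|+\ell=o(L)$, it follows that
$$\eps\varrho|D|\geq e^{-(1+o(1))L}.$$
If $|S(0)|>3\varrho|D|$, then $|S(c)|\geq\varrho|D|$ for all $c$, by \eqref{response}. Otherwise, the error term in \eqref{response} is less than $\eps\varrho|D|$. Then $|S(c)|\geq\eps\varrho|D|$ for all $c$ outside the disc $|c+S(0)/D|\leq2\eps\varrho$, whose probability is at most $4\eps^2$.

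Let $s_0$ be the real time at which $|w_2^0|$ first reaches $d$; it is bounded as $\eps\to0$. By Lemma \ref{lem:param}, the point $(\theta,0)$ of $\Sigma_1$ is $\Gamma(s_0+O(\eps^N),\theta+{\rm const}+O(\eps^N))$, with the errors estimated in $C^1$. So, by \eqref{main},
$$f_1(\theta)=\hat S_1e^{ik\cdot\theta}+O\bigl(\eps^N|\hat S_1|+e^{-(1+5\eta_1)L}\bigr)$$
in $C^1$, where $|\hat S_1|$ is comparable to $|S|$. Hence, inequality \eqref{event} for $j=1$ fails with probability at most $4\eps^2$. When it holds, the last formula and \eqref{upper} give \eqref{single}. The same argument applies to $j=2,3$.
\end{proof}

\section{Birth of hyperbolic attractors from the heteroclinic cycle}\label{sec6}

In this section we show that a splitting of the form \eqref{single} produces a solenoid. All variables are real now. Let $T_j$ be the map from $\Sigma_j$ to $\Sigma_{j+1}$ along the trajectories of \eqref{scaled}. Put
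$$\nu'=(1-\eta_1)\nu,\qquad\delta=\exp\bigl(-(1+2\eta_1)\max_jL_j\bigr).$$
Condition B3 implies $\nu'>1$ and
$$(1-\eta_1)\nu'\min_jL_j\geq(1+6\eta_1)\max_jL_j .$$
Therefore, if \eqref{event} holds, then by Theorem \ref{th:split}
\begin{equation}\label{gap}
\delta/|f_j|\quad\text{and}\quad|f_j|^{\nu'}/\delta\quad\text{are smaller than any power of }\eps .
\end{equation}

\begin{proposition}\label{prop:map}
Let $d$ be sufficiently small, let $\eps$ be small and $\eta$-regular, and let \eqref{event} hold. Then $T_j$ is defined for $|y|\leq\delta$. In the coordinates $\theta$ and $Y=y/\delta$, it has the form
\begin{equation}\label{Tj}
\bar\theta=A_j\theta+{\rm const}+O(\eps^N),\qquad\bar Y=O(\eps^N),
\end{equation}
where the error terms are estimated in the $C^1$-norm.
\end{proposition}

\begin{proof}
Let $j=1$. Consider a trajectory which starts on $\Sigma_1$ with $|y|\leq d_1$ and $\zeta=\zeta(0)\neq0$, where $d_1\ll d$ is fixed. After a bounded time it enters the $O(d)$-neighborhood of $P_2$, and it stays there until it crosses $\Sigma_2$. In this neighborhood, \eqref{zetadot} gives $d\ln|\zeta|/dt=\lambda_2^u/2+O(d)$. So the flight time is
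\begin{equation}\label{time}
\tau=\bigl(2/\lambda_2^u+O(d)\bigr)\ln\frac1{|\zeta(0)|}+O(1).
\end{equation}

Write $w_2=re^{i\theta_2}$. Formula \eqref{coords} defines the deviation $\bar y=(r,w_1)-h^u(\theta_2,w_3)$ from $W^u_{loc}(P_2)$ in the whole neighborhood of $P_2$. In the coordinates $(\theta_2,w_3,\bar y)$, the function $d\bar y/dt$ vanishes at $\bar y=0$. Its derivative with respect to $\bar y$ equals $\mathsf L+O(d)$. Here $\mathsf L$ is constant and diagonal, with the entry $-m_2$ for $r$ and an entry with the real part $-\lambda_2^s/2$ for $w_1$. Its derivative with respect to $(\theta_2,w_3)$ is $O(|\bar y|)$. Thus, $\bar y$ decays at a rate at least $\min(m_2,\lambda_2^s/2)-O(d)$. For small $d$, we obtain on $\Sigma_2$
\begin{equation}\label{contract}
|\bar y|=O\bigl(|\zeta(0)|^{\nu'}\bigr),\qquad\text{where}\quad\zeta(0)=f_1(\theta)+O(|y|).
\end{equation}
Now let $|y|\leq\delta$. By \eqref{gap}, we have $|\zeta(0)|\asymp|f_1|$ and $\bar Y=O(\eps^N)$. Also, $\tau\asymp L_1$, so $\tau\leq1/\eps$.

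To estimate the derivatives, we use along the whole passage the coordinates $x=(r,w_1)$ and $\phi=(\theta_2,\ln\zeta)$. By \eqref{small}, \eqref{zeta}, and \eqref{zetadot}, in these coordinates $X$ differs by $O(\eps^N)$, in the $C^1$-norm, from the field $X^0$ with $w_3$ replaced by $\zeta$. The latter field depends on $\phi$ only through $|\zeta|^2$. Hence, near $P_2$, the variational equations are
$$
\dot v_x=(\mathsf L+O(d))\,v_x+O(|\zeta|^2+\eps^N)\,v_\phi,\qquad\dot v_\phi=O(1)\,v_x+O(|\zeta|^2+\eps^N)\,v_\phi .
$$
Without the terms containing $v_\phi$, the forward evolution operator of this system is bounded, because $v_x$ decays exponentially. The coefficients of the omitted terms have bounded integrals, because $|\zeta|$ grows exponentially and $\tau\leq1/\eps$. On the initial part of the trajectory, the time is bounded and the fast terms are isometries. We conclude that the forward linearized flow between any two moments of the passage is bounded uniformly in $\eps$.

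It follows that the variation of $\bar y$ at time $\tau$ is $O((1+\tau)|\zeta(0)|^{\nu'})$ times the initial variation of $(x,\phi)$. The variation of the flight time is bounded, and $d\bar y/dt=O(|\bar y|/\eps)$. Since $X=O(1/\eps)$, the coordinates $(\bar\theta,\bar y)$ of the point on $\Sigma_2$ satisfy
\begin{equation}\label{rough}
\frac{\partial\bar\theta}{\partial(x,\phi)}=O(\eps^{-1}),\qquad\frac{\partial\bar y}{\partial(x,\phi)}=O\bigl(\eps^{-1}|f_1|^{\nu'}\bigr).
\end{equation}

Let $J_1,J_2,J_3$ be the vector fields which generate the rotations of $w_1$, $w_2$, $\zeta$, respectively. They commute with $X^0$, so $[X,J_l]=O(\eps^N)$ in the coordinates $(x,\phi)$. By the variation of constants, the linearized flow takes $J_l$ to $J_l+O(\eps^N)$. Consequently, the derivatives of $\bar\theta=(\arg w_2,\arg w_3)$ along $J_1$, $J_2$, $J_3$ are equal to $(0,0)$, $(1,0)$, $(0,1)$, up to $O(\eps^N)$.

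Finally, by \eqref{single} and \eqref{gap}, the coordinate vectors of $\Sigma_1$ are expressed in the coordinates $(x,\phi)$ as
$$
\frac\partial{\partial\theta_1}=J_1+p_1J_3+O(\eps^N),\qquad\frac\partial{\partial\theta_2}=J_2+q_1J_3+O(\eps^N),\qquad\frac\partial{\partial Y}=O\Bigl(\frac\delta{|f_1|}\Bigr).
$$
Together with \eqref{rough} and \eqref{gap}, this gives $DT_1=(A_1\oplus0)+O(\eps^N)$. The map $\theta\mapsto\bar\theta$ is then homotopic to the integer matrix $A_1$, and \eqref{Tj} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Take $\eta$ from Proposition \ref{prop:regular}, and then $H$ as in Section \ref{sec5}. Choose $M_0$ so that all the above estimates hold with $N\geq5$ for $M\geq M_0$. The constant $H$ and the exponents $C$ are bounded in terms of $\eta$, $\omega$, $B$, $D\beta(0)$, $m$, and $s_j$. Indeed, bounded intervals of $\re s$ contribute only powers of $\ell$ to the estimates, and outside them $\rho^0$ is close to the equilibria. By Propositions \ref{prop:open} and \ref{prop:regular}, $M_0$ is locally bounded in $m$.

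The functions $f_j$ depend continuously on $\eps$ and on the coefficients $c_{j,k}$. Let $\mathcal B$ be the random set of small $\eta$-regular $\eps$ for which \eqref{event} fails. By Theorem \ref{th:split} and the Fubini theorem, the expectation of $\int_{\mathcal B}d\eps/\eps$ is at most $\int_0^112\eps\,d\eps$. So, almost surely, $\mathcal B$ has zero logarithmic density. The remaining $\eta$-regular values have lower logarithmic density at least $\alpha$. Take a small $\eps$ among them.

By Proposition \ref{prop:map} and the bound $\|A_j\|\leq1/\eps$, the Poincar\'e map $T=T_3\circ T_2\circ T_1$ of the cross-section $\Sigma_1\cap\{|Y|\leq1\}$ has the form
$$T(\theta,Y)=(A\theta+{\rm const},\,0)+O(\eps^3)$$
in the $C^1$-norm, with $A$ given by \eqref{matrix}. By Lemma \ref{lem:matrix}, Proposition \ref{prop:model} applies with $\gamma=\eps^2$. Thus, the system has a solenoid, and $|z|=O(\sqrt\eps)$ on it.

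A trajectory which starts sufficiently close to the cycle either tends to one of the orbits $P_j$ or meets some $\Sigma_j$ with $|y|\leq d_1$. For small $d_1$, estimates \eqref{contract} and \eqref{gap} and the inequality $\nu'>1$ give $|\bar y|\leq\max(|y|/2,\delta)$ at each subsequent passage. So the trajectory either falls on the stable manifold of some $P_j$ or enters the region $|y|\leq\delta$. This proves item (1).

A narrow cone around the eigenvector of $\Lambda_1$ is invariant under $DT$. Its vectors are expanded by a factor comparable to $|\Lambda_1|$, and $\|DT\|=O(|\Lambda_1|)$. By Lemma \ref{lem:matrix}, $\ln|\Lambda_1|\asymp\ell$. By \eqref{time} and \eqref{orders}, the return time in the original system \eqref{NF} is comparable to $\eps^{-1}\sqrt{\ell/\eps}$. The ratio of these two quantities is comparable to $\eps^{3/2}\sqrt\ell$. This proves item (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
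We may assume $\alpha>0$. Choose an integer $n$ such that $1-6\sqrt3/n>\alpha$, and take the coefficients $a_{jl}$ of Proposition \ref{prop:example} with $b=2$. Let $\mathcal U$ consist of the pairs $(\omega,B)$ such that $\max\omega_j<2\min\omega_j$ and $\re B$ lies in a small neighborhood of $(a_{jl})$; the matrix $\im B$ is arbitrary. Let $\mathcal C$ be the cone over a small neighborhood of $m=(1,1,1)$. By Propositions \ref{prop:open} and \ref{prop:example}, assumptions A1, A2 hold for all $m$ in the closure of this neighborhood, with $\nu>n$ and $\Theta<3$. By compactness, for a given family Theorem \ref{th2} applies to all these $m$ with the same $M_0$.

By structural stability, the set of pairs $((c_{j,k}),\mu)$ for which there is a solenoid in the ball $|z|<|\mu|^{1/3}$ is open, and hence measurable. For every ray in $\mathcal C$, this set almost surely has lower logarithmic density at least $\alpha$ on the ray. By the Fubini theorem, almost surely this is true for almost all rays at once. The measure $d\mu/|\mu|^3$ is the product of $d|\mu|/|\mu|$ and the area on the unit sphere. So the Fatou lemma gives the same lower bound for the density in $\mathcal C$.
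\end{proof}

\end{document}
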